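\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{exe}[thm]{Example}

\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Fol}{\textnormal{F\o l}}
\newcommand{\sm}{\smallsetminus}

\title[Higman's group and invariant means]
{Higman's group, invariant means, and amenable groups with few conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69, 20F65, 43A07}
\keywords{Conjugacy growth, Higman's group, amenable action, F\o lner function}

\begin{document}

\begin{abstract}
It is shown that Higman's group cannot preserve a mean on a set without fixing a point:
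all its Schreier graphs with more than one vertex satisfy
one and the same linear isoperimetric inequality.
In particular it has no non-trivial amenable quotient.
This extends Higman's theorem of 1951 from finite groups to amenable groups and amenable actions.
\par
The proof rests on an inequality for almost invariant sets,
which applies whenever one permutation conjugates another to a proper power.
Such relations abound in groups of small conjugacy growth.
We deduce that, in a finitely generated amenable group which is not a torsion group,
sublogarithmic conjugacy growth forces the F\o lner function to exceed every iterated exponential,
and bounded conjugacy growth forces it to exceed a tower of exponentials of height $cn^{1/5}$.
\end{abstract}

\maketitle

\begin{flushright}
\emph{On a souvent besoin d'un plus petit que soi.}\\
(La Fontaine, \emph{Le Lion et le Rat}.)
\end{flushright}

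\section{\textbf{Conjugacy growth and chains of conjugations}}
\label{sectionstatements}

Consider a group $G$ with a generating set $S$ and the associated word length $\ell_{G,S}$.
Write $\gamma_{G,S}(n)$ for the number of conjugacy classes
whose shortest elements have length $n$.
When these numbers are finite, they are the coefficients of the
\textbf{conjugacy growth series} $C_{G,S}(q)$, and we set
$$
c_{G,S}(n) \, = \, \gamma_{G,S}(0) + \gamma_{G,S}(1) + \cdots + \gamma_{G,S}(n) .
$$

Bacher and de la Harpe \cite{BaHa--18} computed $C_{G,S}$
for several locally finite groups with infinite generating sets.
For the finitary symmetric group and its transpositions,
$\gamma_{G,S}$ is the partition function, which grows subexponentially.
One is led to ask how few conjugacy classes an amenable group can have when $S$ is finite.
Without amenability there is essentially no restriction \cite{HuOs--13},
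and Osin has infinite finitely generated groups with $C_{G,S}(q) = 1+q$ \cite{Osin--10}.
On the other hand, finitely generated solvable groups have exponential conjugacy growth
unless they are virtually nilpotent \cite{BrCo--10},
and Guba and Sapir conjectured that the same holds for amenable groups \cite{GuSa--10}.
The extreme case is that of groups with finitely many conjugacy classes.

When classes are scarce, elements become conjugate to their own powers,
and the same then happens to the conjugating elements.
This produces configurations of the following kind.

\begin{defn}
\label{defchain}
A \textbf{chain} in a group is a finite or infinite sequence $a_0, a_1, a_2, \hdots$ such that
$$
a_{i+1}^{-1} a_i a_{i+1} \, = \, a_i^{n_i}
\hskip.5cm \text{with} \hskip.2cm n_i \in \Z , \hskip.2cm \vert n_i \vert \ge 2 .
$$
A \textbf{closed chain} of length $k$ is a family indexed by $\Z/k\Z$
which satisfies such relations for all $i$.
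\textbf{Higman's group} is
$$
H_k \, = \, \big\langle a_i \hskip.2cm (i \in \Z/k\Z) \ \big\vert \
a_{i+1}^{-1} a_i a_{i+1} = a_i^2 \big\rangle , \hskip.5cm k \ge 4 .
$$
\end{defn}

Higman showed that $H_4$ is infinite and has no non-trivial finite quotient \cite{Higm--51};
the same holds for all $k \ge 4$.
His argument is a descent: in a finite group, the least prime divisor of the order of $a_i$
decreases along the chain, which is absurd if the chain is closed.
It says nothing about elements of infinite order,
and $H_4$ has a wealth of infinite quotients, being SQ-universal \cite{Schu--71}.
Our purpose is to exhibit a quantity that decreases along chains of elements of infinite order,
in the presence of amenability.

Groups act on the left.
Let $g$ be a permutation of a set $Y$ and let $F \subset Y$ be finite and non-empty.
We say that $F$ is \textbf{$\delta$-invariant} under $g$ if
$\vert gF \sm F \vert \le \delta \vert F \vert$.
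A \textbf{mean} on $Y$ is a finitely additive probability measure defined on all subsets of $Y$.

\begin{thm}
\label{thmHigman}
Let $k \ge 4$ and let $H_k$ act on a set $Y$ without a global fixed point.
Every non-empty finite subset $F$ of $Y$ satisfies
$$
\max_{i \in \Z/k\Z} \vert a_i F \sm F \vert \, \ge \, (2k+1)^{-8k-4} \, \vert F \vert .
$$
\end{thm}

\begin{cor}
\label{corHigman}
Let $k \ge 4$.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item\label{icor}
Every homomorphism from $H_k$ to an amenable group is trivial.
\item\label{iicor}
For every action of $H_k$ on a set, every invariant mean
gives full mass to the global fixed points.
In particular $H_k$ has no proper co-amenable subgroup.
\item\label{iiicor}
If $H_k$ acts on a standard probability space, preserving the measure
and with a hyperfinite orbit relation, then almost every point is fixed.
\end{enumerate}
\end{cor}

As far as we know, already \ref{icor} is new.
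It shows that the simple quotients of $H_4$,
for the sake of which Higman introduced the group, are all non-amenable;
see \cite{SoVa--26} for recent examples of such quotients.
Claim \ref{iicor} is the fixed point property of Glasner and Monod \cite{GlMo--07},
and implies Property FM of \cite{Corn--15}.
Its usual source is Kazhdan's Property (T), which $H_k$ does not have,
since it is a non-trivial amalgam.

With other exponents, finite quotients can occur: if all $n_i$ are equal to $n \ge 3$,
the group $(\Z/(n-1)\Z)^k$ is generated by a closed chain.
Infinite orbits, however, are always excluded.

\begin{thm}
\label{thmclosed}
Let $(a_i)_{i \in \Z/k\Z}$ be a closed chain of permutations of a set $Y$,
with arbitrary exponents $\vert n_i \vert \ge 2$.
Let $0 < \delta \le 1$ and let $F \subset Y$ be $\delta$-invariant under all $a_i$.
Then at most $50 k \delta^{1/4} \vert F \vert$ points of $F$
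have an infinite orbit under some $a_i$.
\par
In particular, in an amenable group, the terms of a closed chain have finite orders.
\end{thm}

We return to conjugacy growth.
For $G$ amenable and $S$ finite, the \textbf{F\o lner function} $\Fol_{G,S}(n)$
is the least size of a non-empty finite subset of $G$
that is $(1/n)$-invariant under left multiplication by every element of $S$.
Set $\exp_0(t) = t$ and $\exp_{k+1}(t) = 2^{\exp_k(t)}$.

\begin{thm}
\label{thmgrowth}
Let $G$ be an amenable group with a finite generating set $S$
and with an element of infinite order.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item\label{igrowth}
If $\liminf_{n \to \infty} c_{G,S}(n) / \log n = 0$, then, for every $k$,
we have $\Fol_{G,S}(n) \ge \exp_k(n)$ for $n$ large enough.
\item\label{iigrowth}
If $C_{G,S}(q)$ is a polynomial, there is a constant $c > 0$ such that
$\Fol_{G,S}(n) \ge \exp_{\lfloor c n^{1/5} \rfloor}(2)$ for $n$ large enough.
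\end{enumerate}
\end{thm}

Thus a finitely generated amenable group with finitely many conjugacy classes
either has bounded exponent or has F\o lner sets of tower size.
This falls short of a complete answer.
\emph{We do not know whether an infinite finitely generated amenable group
can have finitely many conjugacy classes.}
Appendix \ref{AppendixA} explains why our argument alone does not decide the question.

\vskip.2cm

Here is the quantity that decreases.
Given a finite subset $F$ of $Y$, a permutation $g$ and a point $x$, set
$$
N_g(x) \, = \, \vert F \cap \langle g \rangle x \vert .
$$
We stress that all points of $F$ on the orbit are counted,
whether or not they are close to $x$.

\begin{prop}
\label{descent}
Let $a, u$ be permutations of $Y$ such that $u^{-1} a u = a^n$ with $\vert n \vert \ge 2$.
Let $0 < \delta \le 1$ and let $F \subset Y$ be $\delta$-invariant under $a$ and $u$.
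Then the set
$$
Z \, = \, \Big\{ x \in F \ \Big\vert \
\langle a \rangle x \text{ and } \langle u \rangle x \text{ are infinite, and }
N_a(x) \le 2^{\sqrt{N_u(x)}} \Big\}
$$
has at most $33 \, \delta^{1/4} \vert F \vert$ elements.
\end{prop}

\begin{exe}
Let $Y$ be the Baumslag--Solitar group $\langle a, u \mid u^{-1} a u = a^2 \rangle$, and let
$$
F \, = \, \{ u^j a^m \mid 0 \le j < r, \hskip.2cm 0 \le m < 2^r \} .
$$
Since $a u^j a^m = u^j a^{m + 2^j}$, the set $F$ is $(1/r)$-invariant under $a$ and $u$.
At the point $u^j a^m$, we have $N_u = r$ and $N_a = 2^{r-j}$.
The proposition says that a disproportion of this kind is present in every almost invariant set,
even if $N_u$ is very large compared with $1/\delta$ and varies wildly from one point to another.
\end{exe}

\begin{rem}
(i)
Higman's theorem has been extended in another direction by Thom \cite{Thom--12},
to approximations by finite groups with commutator-contractive length functions.
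On the question whether $H_4$ is sofic, see \cite{HeJu--19} and \cite{KaKR--19}.
Theorem \ref{thmHigman} concerns genuine actions and does not answer that question.

\vskip.2cm

(ii)
Lower bounds for F\o lner functions, obtained by iterating an exponential gap,
are due to Erschler for iterated wreath products \cite{Ersc--03}
and to Moore for Thompson's group \cite{Moor--13}.
The counting of ``light'' orbits in Lemma \ref{lemlight} is adapted from
the heavy and light edges of Sleator and Tarjan \cite{SlTa--83}.
Lemma \ref{lemprime} is Higman's argument on least primes, applied to one orbit at a time.
\end{rem}

\subsection*{Overview}
Proposition \ref{descent} is proved in Section \ref{sectiondescent}.
Section \ref{sectionclosed} treats infinite orbits of closed chains, then finite orbits,
and contains the proofs of Theorems \ref{thmclosed} and \ref{thmHigman}
and of Corollary \ref{corHigman}.
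Theorem \ref{thmgrowth} is proved in Section \ref{sectiongrowth}.
In Appendix \ref{AppendixA}, we describe an amenable group
containing a chain which is closed up to conjugation.
The only outside result used in the proofs is F\o lner's criterion,
recalled in Subsection \ref{subsectioncor}.

\section{\textbf{Proof of Proposition \ref{descent}}}
\label{sectiondescent}

The following remark will be used repeatedly.

\begin{obs}
\label{obsorbits}
Let $F$ be $\delta$-invariant under $g$.
An infinite $g$-orbit which meets $F$ contains a point of $gF \sm F$.
Hence at most $\delta \vert F \vert$ infinite $g$-orbits meet $F$.
Consequently, for $T > 0$, at most $T \delta \vert F \vert$ points $x \in F$
have an infinite $g$-orbit and satisfy $N_g(x) \le T$.
\end{obs}

\subsection{A counting lemma}
No invariance is assumed in this subsection.

\begin{lem}
\label{lemlight}
Let $a, u$ be permutations of $Y$ such that $u^{-1} a u = a^n$ with $\vert n \vert \ge 2$.
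Let $E$ be a finite set of points with infinite $a$-orbits,
and let $\beta$ be the number of $u$-orbits which meet $E$.
For every real number $K \ge 1$, the set
$$
D \, = \, \big\{ x \in E \ \big\vert \ ax \in E \hskip.2cm \text{and} \hskip.2cm
\vert E \cap \langle a \rangle x \vert \le K \big\}
$$
has at most $2 \beta (\log_2 K + 3)$ elements.
\end{lem}

\begin{proof}
\emph{First step: parents.}
For every $y \in Y$, we have $u^{-1} \langle a \rangle y = \langle a^n \rangle u^{-1} y$.
Thus $u^{-1}$ maps each $a$-orbit $C$ into a single $a$-orbit,
which we denote by $C^{\uparrow}$ and call the \textbf{parent} of $C$.

Let $x$ have an infinite $a$-orbit.
The $a$-orbits of $ux$ and $uax$ both have parent $\langle a \rangle x$, and they are distinct.
Indeed, $uax = a^m u x = u a^{nm} x$ would imply $a^{nm-1} x = x$, hence $nm = 1$.

\vskip.2cm

\emph{Second step: weights.}
Set $\widehat E = \bigcup_{j \le 1} u^j E$.
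This set lies in $\beta$ orbits of $u$, contains $uE$,
and satisfies $u^{-1} \widehat E \subset \widehat E$.
The \textbf{weight} of an $a$-orbit $C$ is
$$
w(C) \, = \, \vert \widehat E \cap C \vert \, \in \, \N \cup \{\infty\} ,
$$
and we write $w(y)$ for $w(\langle a \rangle y)$.
Since $u^{-1}$ is injective and maps $\widehat E$ into itself,
we have $w(C^{\uparrow}) \ge w(C)$, and more precisely
\begin{equation}
\label{eqweights}
w(C^{\uparrow}) \, \ge \, w(C) + w(C')
\hskip.5cm \text{if $C \ne C'$ have the same parent.}
\end{equation}

In this situation, at least one of $w(C), w(C')$ is finite.
Indeed, an $a$-orbit of infinite weight meets some $u$-orbit
in two points $y$ and $u^{-m} y$ with $m \ge 1$,
so that it is a periodic point of the map $C \mapsto C^{\uparrow}$;
and every map is injective on the set of its periodic points.

Call an $a$-orbit $C$ \textbf{light} if
$0 < w(C) < \infty$ and $2 w(C) \le w(C^{\uparrow})$.

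\vskip.2cm

\emph{Third step: from $D$ to light orbits.}
Let $x \in D$.
The points $ux$ and $uax$ are in $uE \subset \widehat E$,
so that their $a$-orbits have positive weights.
The smaller of these two weights is finite, and the corresponding orbit is light by (\ref{eqweights}).
Choose $y(x) \in \{ux, uax\}$ in a light orbit.
The map $x \mapsto y(x)$ is at most two-to-one.

Let $C$ be a light orbit which contains some $y(x)$.
Then $C^{\uparrow} = \langle a \rangle x$ contains at most $K$ points of $E$,
so that $C$ contains at most $K$ points of $uE$.
It also contains at most $w(C)$ points of $uE$. Therefore
\begin{equation}
\label{eqsum}
\vert D \vert \, \le \, 2 \sum_{C \text{ light}} \min \{ K, w(C) \}
\, = \, 2 \sum_{\substack{y \in \widehat E \\ \langle a \rangle y \text{ light}}}
\min \Big\{ \frac{K}{w(y)}, 1 \Big\} .
\end{equation}

\vskip.2cm

\emph{Fourth step: summation along the orbits of $u$.}
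Consider two distinct points of the last sum which lie in the same $u$-orbit.
They can be written $y$ and $u^{-m} y$ with $m \ge 1$, and then
$$
w(u^{-m} y) \, \ge \, w(u^{-1} y) \, \ge \, 2 w(y) .
$$
Hence the weights of those points of the sum which lie in a given $u$-orbit,
listed in increasing order, are at least $1, 2, 4, \hdots$.
The contribution of this $u$-orbit to the last sum of (\ref{eqsum}) is thus at most
$$
\sum_{i \ge 0} \min \{ K 2^{-i}, 1 \} \, \le \, (\log_2 K + 1) + 2 .
$$
There are $\beta$ orbits to consider, and the lemma follows.
\end{proof}

\subsection{End of the proof}
Let $a, u, F, Z$ be as in Proposition \ref{descent}.
We show first that
\begin{equation}
\label{eqpairs}
\big\vert \{ x \in Z \mid a^j x \in Z \} \big\vert \, \le \, 31 \, \delta^{1/2} \vert F \vert
\hskip.5cm \text{for all} \hskip.2cm j \ge 1 .
\end{equation}

For $r \ge 0$, let $\beta_r$ be the number of infinite $u$-orbits $O$
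with $\vert F \cap O \vert \ge 2^r$, and set
$$
E_r \, = \, \{ y \in Z \mid N_u(y) \ge 2^r \} ,
\hskip1cm
K_r \, = \, 2^{2^{(r+1)/2}} .
$$
The set $E_r$ meets at most $\beta_r$ orbits of $u$.
Suppose that $x$ and $a^j x$ are both in $Z$, and define $r \ge 0$ by
$$
2^r \, \le \, \min \{ N_u(x), N_u(a^j x) \} \, < \, 2^{r+1} .
$$
Both points are then in $E_r$.
Since $N_a(x) = N_a(a^j x)$, the inequality which defines $Z$,
applied at the point where the minimum is attained, gives
$$
\vert E_r \cap \langle a^j \rangle x \vert \, \le \, N_a(x) \, \le \, K_r .
$$
As $u^{-1} a^j u = (a^j)^n$, Lemma \ref{lemlight} applies to $a^j$, $u$, $E_r$ and $K_r$.
The left-hand side of (\ref{eqpairs}) is therefore at most
$$
\aligned
\sum_{r \ge 0} 2 \beta_r \big( 2^{(r+1)/2} + 3 \big)
\, &\le \, 2 (3 + \sqrt 2) \sum_O \ \sum_{r \, : \, 2^r \le \vert F \cap O \vert} 2^{r/2}
\\
\, &\le \, 2 (3 + \sqrt 2)(2 + \sqrt 2) \sum_O \vert F \cap O \vert^{1/2} ,
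\endaligned
$$
where $O$ runs over the infinite $u$-orbits which meet $F$.
There are at most $\delta \vert F \vert$ of them by Observation \ref{obsorbits}.
By the Cauchy--Schwarz inequality, the last sum is at most $\delta^{1/2} \vert F \vert$.
Since $2 (3 + \sqrt 2)(2 + \sqrt 2) < 31$, this proves (\ref{eqpairs}).

\vskip.2cm

Now set $J = \lfloor \delta^{-1/4} \rfloor \ge 1$, and
$$
Z' \, = \, \{ x \in Z \mid a^j x \notin Z \hskip.2cm \text{for} \hskip.2cm 1 \le j \le J \} .
$$
By (\ref{eqpairs}), we have
$\vert Z \sm Z' \vert \le 31 J \delta^{1/2} \vert F \vert \le 31 \, \delta^{1/4} \vert F \vert$.
The sets $Z', aZ', \hdots, a^J Z'$ are pairwise disjoint.
They lie in $F \cup aF \cup \cdots \cup a^J F$,
which has at most $(1 + J\delta) \vert F \vert$ elements. Hence
$$
\vert Z' \vert \, \le \, \frac{1 + J \delta}{J+1} \, \vert F \vert
\, \le \, (\delta^{1/4} + \delta) \vert F \vert \, \le \, 2 \delta^{1/4} \vert F \vert ,
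$$
and $\vert Z \vert \le 33 \, \delta^{1/4} \vert F \vert$.
\hfill $\square$

\section{\textbf{Proof of Theorems \ref{thmclosed} and \ref{thmHigman},
and of Corollary \ref{corHigman}}}
\label{sectionclosed}

\begin{lem}
\label{lemperiodic}
Let $a, u$ be permutations such that $u^{-1} a u = a^n$.
Suppose that $u^L$ fixes both $x$ and $a^j x$, for some $L \ge 1$ and $j \in \Z$.
Then $a^{j(n^L - 1)}$ fixes $x$.
\par
In particular, if $\vert n \vert \ge 2$, an infinite $a$-orbit
contains at most one point whose $u$-orbit is finite.
\end{lem}

\begin{proof}
We have $a^{j n^L} x = u^{-L} a^j u^L x = u^{-L} a^j x = a^j x$.
For the second claim, take for $L$ a common multiple of the lengths of the two $u$-orbits,
and note that $n^L \ne 1$.
\end{proof}

\subsection{Infinite orbits: proof of Theorem \ref{thmclosed}}
Let $I_i$ be the set of points of $F$ with an infinite $a_i$-orbit.
By Lemma \ref{lemperiodic} and Observation \ref{obsorbits},
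we have $\vert I_i \sm I_{i+1} \vert \le \delta \vert F \vert$.
The indices being cyclic, a point which lies in some but not in all of the $I_i$
lies in some $I_i \sm I_{i+1}$.
There are thus at most $k \delta \vert F \vert$ such points.

Consider next the points of $\bigcap_i I_i$.
By Proposition \ref{descent}, all but at most $33 k \delta^{1/4} \vert F \vert$ of them satisfy
$$
N_{a_i}(x) \, > \, 2^{\sqrt{N_{a_{i+1}}(x)}}
\hskip.5cm \text{for all} \hskip.2cm i \in \Z/k\Z .
$$
For such a point $x$, let $t$ be the largest of the numbers $N_{a_i}(x)$.
Then $t > 2^{\sqrt t}$, which forces $t \le 15$.
In particular $N_{a_0}(x) \le 15$, and by Observation \ref{obsorbits}
there are at most $15 \delta \vert F \vert$ such points. Altogether,
$$
\Big\vert \bigcup_i I_i \Big\vert \, \le \,
\big( k \delta + 33 k \delta^{1/4} + 15 \delta \big) \vert F \vert
\, \le \, 50 k \delta^{1/4} \vert F \vert .
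$$

For the last claim, let the group act on itself by left multiplication.
If some $a_i$ has infinite order, all its orbits are infinite.
Then no finite set is $\delta$-invariant under all $a_i$ for $\delta < (50k)^{-4}$,
and the group is not amenable.
\hfill $\square$

\subsection{Finite orbits}
Let now $H_k$ act on $Y$.
If the $a_i$-orbit of $x$ is finite, denote by $p_i(x)$ the least prime divisor of its length,
with $p_i(x) = \infty$ when $a_i x = x$.
Call $x$ \textbf{$i$-exceptional} if its orbits under $a_i$ and $a_{i+1}$ are both finite and
$$
p_i(x) \, < \, \infty , \hskip1cm p_{i+1}(x) \, \ge \, p_i(x) .
$$
These are the points at which Higman's descent fails.

\begin{lem}
\label{lemprime}
Let $C$ be a finite $a_i$-orbit of length at least $2$,
and let $p$ be the least prime divisor of $\vert C \vert$.
For every finite subset $F$ of $Y$, the number of $i$-exceptional points in $F \cap C$ is at most
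$$
\frac{\vert F \cap C \vert}{p} \, + \, \vert (a_i F \sm F) \cap C \vert .
$$
\end{lem}

\begin{proof}
Suppose that $x$ and $a_i^j x$ are $i$-exceptional points of $C$.
Let $L$ be the product of the lengths of their $a_{i+1}$-orbits.
All prime divisors of $L$ are at least $p$, so that $L$ is coprime to $p-1$.
By Lemma \ref{lemperiodic}, the length $\vert C \vert$, and hence $p$, divides $j (2^L - 1)$.
If $p$ divided $2^L - 1$, then $p$ would be odd,
and the order of $2$ modulo $p$ would be a common divisor of $L$ and $p-1$ larger than $1$.
Hence $p$ divides $j$.

If $C \subset F$, it follows that $C$ contains at most $\vert C \vert / p$ such points.
Otherwise, $F \cap C$ is the disjoint union of $\vert (a_i F \sm F) \cap C \vert$ maximal arcs
of the form $\{ y, a_i y, \hdots, a_i^{r-1} y \}$,
and such an arc contains at most $r/p + 1$ points which are $i$-exceptional.
\end{proof}

\subsection{Proof of Theorem \ref{thmHigman}}
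Suppose that $H_k$ has no global fixed point in $Y$.
Let $F$ be $\delta$-invariant under all $a_i$, with $0 < \delta \le 1$.
We have to show that $\delta \ge (2k+1)^{-8k-4}$.

Let $I$ be the set of points of $F$ which have an infinite orbit under some $a_i$.
By Theorem \ref{thmclosed},
$$
\eta \, := \, \vert I \vert + \delta \vert F \vert \, \le \, 51 k \delta^{1/4} \vert F \vert .
$$
For $x \in F \sm I$, set $\pi(x) = \min_i p_i(x)$.
This is a prime, because $x$ is not a global fixed point.
For an integer $m \ge 2$, set
$$
f(m) \, = \, \big\vert \{ x \in F \sm I \mid \pi(x) < m \} \big\vert ,
$$
so that $f(2) = 0$.

\vskip.2cm

\emph{Large primes.}
Let $x \in F \sm I$ be such that $\pi(x) \ge 2k$, and choose $i$ with $p_i(x) = \pi(x)$.
Then $x$ is $i$-exceptional and $p_i(x) \ge 2k$.
Summing the bound of Lemma \ref{lemprime} over the relevant $a_i$-orbits, and then over $i$, we obtain
\begin{equation}
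\label{eqlarge}
\big\vert \{ x \in F \sm I \mid \pi(x) \ge 2k \} \big\vert
\, \le \, k \Big( \frac{\vert F \vert}{2k} + \delta \vert F \vert \Big)
\, = \, \frac{\vert F \vert}{2} + k \delta \vert F \vert .
\end{equation}

\vskip.2cm

\emph{Small primes.}
For a prime $p$, let $P_{i,p}$ be the set of points $x \in F$
with a finite $a_i$-orbit and $p_i(x) = p$.
A point of $P_{i,p}$ which is neither $i$-exceptional nor in $I$
satisfies $\pi(x) \le p_{i+1}(x) < p$.
By Lemma \ref{lemprime},
$$
\vert P_{i,p} \vert \, \le \,
\frac{\vert P_{i,p} \vert}{p} + \delta \vert F \vert + \vert I \vert + f(p) ,
$$
and therefore $\vert P_{i,p} \vert \le 2 (f(p) + \eta)$.
Since $f(p+1) - f(p) \le \sum_i \vert P_{i,p} \vert$, we have
$$
f(p+1) + \eta \, \le \, (2k+1) \big( f(p) + \eta \big) .
$$
The same inequality holds for a composite integer $p$, for which $f(p+1) = f(p)$.
By induction,
\begin{equation}
\label{eqsmall}
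\vert I \vert + f(2k) \, \le \, f(2k) + \eta \, \le \, (2k+1)^{2k-2} \, \eta .
\end{equation}

\vskip.2cm

\emph{Conclusion.}
The left-hand sides of (\ref{eqlarge}) and (\ref{eqsmall}) add up to $\vert F \vert$. Hence
$$
\frac12 \, \le \, k \delta + 51 k (2k+1)^{2k-2} \delta^{1/4}
\, \le \, 52 k (2k+1)^{2k-2} \delta^{1/4} .
$$
For $k \ge 4$, we have $104 k \le (2k+1)^3$,
and it follows that $\delta^{1/4} \ge (2k+1)^{-2k-1}$.
\hfill $\square$

\subsection{Proof of Corollary \ref{corHigman}}
\label{subsectioncor}
We use F\o lner's criterion for actions \cite{Gree--69, Rose--73}:
\emph{if a group acts on a set $Y$ and preserves a mean, then,
for every finite subset $S$ of the group and every $\delta > 0$,
some non-empty finite subset of $Y$ is $\delta$-invariant under all elements of $S$.}

\vskip.2cm

\ref{iicor}
The complement $Y_0$ of the set of global fixed points is invariant.
If an invariant mean gave positive mass to $Y_0$,
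its normalized restriction would be an invariant mean on $Y_0$.
By the criterion, this would contradict Theorem \ref{thmHigman}.
A subgroup $K$ is co-amenable when $H_k/K$ carries an invariant mean,
and $H_k/K$ has a global fixed point only if $K = H_k$.

\vskip.2cm

\ref{icor}
Subgroups of amenable groups are amenable.
The kernel of a homomorphism to an amenable group is therefore co-amenable, and \ref{iicor} applies.

\vskip.2cm

\ref{iiicor}
Suppose that the set of non-fixed points has positive measure.
Restrict the action to this set, and let $\mu$ be the normalized measure.
Up to a null set, the orbit relation is an increasing union
of measurable equivalence relations $R_m$ with finite classes $R_m[x]$.
Since $\mu$ is invariant, averaging a function over these classes preserves its integral. Thus
$$
\int \sum_i \frac{\vert a_i R_m[x] \sm R_m[x] \vert}{\vert R_m[x] \vert} \, d\mu(x)
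\, = \, \sum_i \mu \{ x \mid a_i x \notin R_m[x] \} ,
$$
which tends to $0$ when $m \to \infty$.
By Theorem \ref{thmHigman}, the integrand is everywhere at least $(2k+1)^{-8k-4}$, a contradiction.
\hfill $\square$

\section{\textbf{Amenable groups of small conjugacy growth}}
\label{sectiongrowth}

In this section, $G$ acts on itself by left multiplication and $S$ is a finite generating set.
If $F$ is $\delta$-invariant under the elements of $S$, the same holds for their inverses,
and $F$ is $\ell_{G,S}(g) \delta$-invariant under every $g \in G$.

\begin{lem}
\label{lemchain}
Suppose that $G$ has an element of infinite order and that
$\liminf_{n \to \infty} c_{G,S}(n) / \log n = 0$.
Then $G$ contains an infinite chain of elements of infinite order.
\end{lem}

\begin{proof}
Let $g$ have infinite order.
The elements $g^{2^i}$ with $0 \le i \le \log_2 (n / \ell_{G,S}(g))$ have length at most $n$.
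For a suitable $n$, there are more than $c_{G,S}(n)$ of them, so that two are conjugate.
Hence there are a positive power $a$ of $g$, an element $u$ and an integer $m \ge 2$
such that $u^{-1} a u = a^m$.
For $t \ge 1$, we have $u^{-t} a u^t = a^{m^t} \ne a$.
This shows that $u$ has infinite order,
and that the pair $(a, u^t)$ is a chain for every $t \ge 1$.

Set $a_0 = a$ and repeat the argument with $u$ in place of $g$.
We obtain a positive power $a_1$ of $u$ which is conjugate to one of its own proper powers,
by an element of infinite order. The chain is completed by induction.
\end{proof}

\begin{lem}
\label{lemtower}
Let $a_0, \hdots, a_k$ be a chain of elements of infinite order in $G$,
and let $F \subset G$ be $\delta$-invariant under all of them, with $\delta > 0$.
Let $s \ge 2$ be a real number such that
$$
33 k \delta^{1/4} + 16 s^2 \delta \, < \, 1 .
$$
Then $\vert F \vert \ge \exp_k(s)$.
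\end{lem}

\begin{proof}
All orbits of all $a_i$ are infinite.
By Proposition \ref{descent} and Observation \ref{obsorbits}, there is a point $x \in F$ such that
$$
N_{a_k}(x) \, > \, 16 s^2
\hskip.5cm \text{and} \hskip.5cm
N_{a_i}(x) \, > \, 2^{\sqrt{N_{a_{i+1}}(x)}}
\hskip.5cm \text{for} \hskip.2cm 0 \le i < k .
$$
If $N_{a_{i+1}}(x) \ge 16 t^2$ with $t \ge 2$,
then $N_{a_i}(x) \ge 2^{4t} \ge 16 (2^t)^2$.
By induction, $\vert F \vert \ge N_{a_0}(x) \ge 16 \exp_k(s)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgrowth}]
In both cases, Lemma \ref{lemchain} provides
an infinite chain $a_0, a_1, \hdots$ of elements of infinite order.
Let $F$ be $(1/n)$-invariant under the elements of $S$.

\vskip.2cm

\ref{igrowth}
Fix $k$, and let $M$ be the largest of the lengths of $a_0, \hdots, a_{k+1}$.
Lemma \ref{lemtower} applies to this chain with $\delta = M/n$ and $s = \sqrt{n/(32M)}$,
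as soon as $n$ is large enough.
For large $n$, we have moreover $2^s \ge n$,
and thus $\vert F \vert \ge \exp_{k+1}(s) \ge \exp_k(n)$.

\vskip.2cm

\ref{iigrowth}
There are finitely many conjugacy classes, so that two terms of the chain are conjugate.
After discarding the first terms, we can assume that $a_d = v a_0 v^{-1}$,
for some $d \ge 1$ and $v \in G$. The elements
$$
b_{jd+i} \, = \, v^j a_i v^{-j} \hskip1cm (j \ge 0, \hskip.2cm 0 \le i < d)
$$
form a chain, because $b_{(j+1)d} = v^j a_d v^{-j}$.
There is a constant $M$ such that, for all $k \ge 1$,
the elements $b_0, \hdots, b_k$ have length at most $Mk$.
Set $k = \lfloor c n^{1/5} \rfloor$ and $\delta = Mk/n$. Then
$$
33 k \delta^{1/4} + 64 \delta \, \le \, 33 M^{1/4} c^{5/4} + 64 M c n^{-4/5} ,
$$
which is less than $1$ if $c$ is small enough.
For $n$ so large that $k \ge 1$, Lemma \ref{lemtower} with $s = 2$ gives $\vert F \vert \ge \exp_k(2)$.
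\end{proof}

\appendix

\section{\textbf{A chain which is closed up to conjugation}}
\label{AppendixA}

The proof of Theorem \ref{thmgrowth}\ref{iigrowth} produces a chain
in which $a_d$ is conjugate to $a_0$,
whereas Theorem \ref{thmclosed} excludes chains in which $a_d$ is equal to $a_0$.
This difference is essential, as the next lemma shows.
The construction is an iteration of twisted wreath products, a classical device,
and we claim no novelty for it.

\begin{lem}
\label{lemexample}
There is an amenable group generated by two elements $a, v$,
such that $a$ has infinite order and $(v a v^{-1})^{-1} a (v a v^{-1}) = a^2$.
\end{lem}

\begin{proof}
For integers $i \le j$, we define a solvable group $K_{i,j}$,
generated by elements $a_i, \hdots, a_j$ of infinite order.
Let $K_{j,j} = \langle a_j \rangle$ be infinite cyclic.
For $i < j$, let $a_{i+1}$ act on $\Z[1/2]$ as multiplication by $1/2$,
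let $M_{i,j}$ be the module induced from $\langle a_{i+1} \rangle$ to $K_{i+1,j}$, and set
$$
K_{i,j} \, = \, M_{i,j} \rtimes K_{i+1,j} , \hskip1cm a_i \, = \, 1 \otimes 1 \in M_{i,j} .
$$
Then $a_{i+1}^{-1} a_i a_{i+1} = a_i^2$.

There is an embedding $K_{i,j} \to K_{i,j+1}$ which maps each $a_m$ to $a_m$.
This is clear for $i = j$, and follows for $i < j$ by descending induction.
Indeed, $M_{i,j}$ is a direct sum of copies of $\Z[1/2]$
indexed by $K_{i+1,j} / \langle a_{i+1} \rangle$,
and this coset space injects into $K_{i+1,j+1} / \langle a_{i+1} \rangle$.
Also, $K_{i,j}$ is by construction a subgroup of $K_{i-1,j}$.

The union $K$ of all $K_{i,j}$ is locally solvable.
Since the construction is invariant under translation of the indices,
$K$ has an automorphism which maps each $a_m$ to $a_{m+1}$.
The corresponding semi-direct product $K \rtimes \langle v \rangle$ is amenable,
and it is generated by $a = a_0$ and $v$.
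\end{proof}

This group is a non-cyclic quotient of Baumslag's one-relator group,
all of whose finite quotients are cyclic \cite{Baum--69}.
The proof of Theorem \ref{thmgrowth}\ref{iigrowth} applies, with $d = 1$,
to it and to every finitely generated amenable group containing it.
All these groups therefore have F\o lner sets of tower size.

\end{document}
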